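\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}{Question}
\newtheorem{assu}{Assumption}
\numberwithin{equation}{section}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\F}{\mathfrak{F}}
\newcommand{\Lo}{\mathfrak{L}}
\newcommand{\fl}[1]{\lfloor#1\rfloor}

\title[Smith theory and degenerate Reeb orbits]{Smith theory and degenerate Reeb orbits\\ on the five-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Reeb flow on the standard contact five-sphere has at least two simple closed orbits. No non-degeneracy, convexity, symmetry or index assumption is made. The main ingredient is a strict Morse inequality, which comes from Smith theory for the Conley indices of the iterates of a hypothetical unique orbit. We contradict this inequality using the pair-of-pants product and a secondary operation on filtered Rabinowitz Floer homology.
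\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Overview}
Let $\Sigma\subset\bbR^{2n}$ be a smooth compact hypersurface which is star-shaped, i.e., transverse to the radial vector field. The standard Liouville form restricts to a contact form $\lambda$ on $\Sigma$, and every Reeb flow on the standard contact sphere arises in this way.

\begin{ques}\label{ques}
How many simple closed Reeb orbits must $\Sigma$ carry?
\end{ques}

Rabinowitz \cite{Rab78} showed that there is at least one. We show that for $n=3$ there is always a second. Before stating this formally, we summarize the earlier work. An irrational ellipsoid has exactly $n$ simple closed orbits, and this is expected to be the minimum.

\begin{conj}[Multiplicity conjecture]\label{conj}
$\Sigma$ carries at least $n$ simple closed Reeb orbits.
\end{conj}

\begin{thm}[\cite{CH16}, \cite{GHHM13}, \cite{LL13}]
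Conjecture \ref{conj} holds for $n=2$.
\end{thm}

In higher dimensions, the following theorem of \c{C}ineli--Ginzburg--G\"urel covers in particular all convex hypersurfaces.

\begin{thm}[Theorem A of \cite{CGG24}]
Conjecture \ref{conj} holds if every closed orbit has lower Conley--Zehnder index at least $n+1$.
\end{thm}

If all closed orbits are non-degenerate, there are at least two simple ones \cite{HL02,AGKM19}. There are at least $n$ if, in addition, all mean indices are at least one \cite{FZ26}. Without such hypotheses, the existence of a second orbit has been open for every $n\geq3$; the problem is recorded in the introductions of \cite{GG20,CGG24,Liu26}. The difficulty is that a degenerate iterate can have arbitrarily large local homology, of both parities. The iterates of a single orbit of low index can then satisfy the usual Morse inequalities.

\subsection{Main result}
We settle the first open dimension.

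\begin{thm}\label{thm:main}
Every smooth compact star-shaped hypersurface $\Sigma\subset\bbR^6$ carries at least two simple closed Reeb orbits.
\end{thm}

\begin{rem}
We do not obtain the third orbit predicted by Conjecture \ref{conj}. The proof uses $n=3$ in an essential way.
\end{rem}

Here is an outline. Suppose $x$ is the only simple orbit. The action functional gives a filtered $S^1$-space whose graded pieces are the Conley indices of the iterates $x^k$, and passing to the fixed set of the cyclic group $C_p$ divides the filtration level by $p$. The homology of the levels has bounded dimension, so the Smith inequality is an equality on arbitrarily long ranges of levels. The graded pieces in such a range repeat those at the bottom of the filtration. Comparing the two gives a strict inequality, Proposition \ref{prop:morse}. For large $p$, this inequality forces all Floquet multipliers of $x$ to be roots of unity. For $p=2$, it forces certain local classes of degree $3$ to have non-zero boundary. We rule this out with pair-of-pants products, except in one family of cases where $-1$ is a multiplier. That family is excluded by a secondary operation attached to the seven-term Batalin--Vilkovisky relation.

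Several of the tools are due to others. The idea of combining a dimension bound with the Smith inequality is from \cite{CGG24}, which uses the Floer-theoretic inequality of \cite{Sei15,SZ21}. Pairs of pants of zero energy are used in \cite{Sei15,CGG20}, and obstruction bundles over covers of orbit cylinders in \cite{Fab11}. The geometric form of the seven-term relation is from \cite{Get94}. We also use the following result.

\begin{thm}[\cite{GHHM13}]\label{thm:sdm}
Let $x$ be a simple isolated closed orbit on a star-shaped $\Sigma\subset\bbR^{2n}$. Suppose $x$ is a symplectically degenerate maximum, i.e., its mean index $\widehat\mu$ is an even integer and the local Floer homology of its return map is non-zero in degree $\widehat\mu+n-1$. Then $\Sigma$ carries infinitely many simple closed orbits.
\end{thm}

\section{Conley index theory}
\subsection{Borel homology}
Coefficients are in $\bbF_p$, for a prime $p$, unless indicated otherwise. For a finite pointed $S^1$-complex $Y$, let $H_*(Y)$ be the reduced homology and $E_*(Y)$ the reduced Borel homology. They are related by the Gysin sequence
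\[
\cdots\to H_i(Y)\to E_i(Y)\xrightarrow{u}E_{i-2}(Y)\xrightarrow{\mathrm{tr}}H_{i-1}(Y)\to\cdots.
\]
The rotation operator $\Delta$ is the composite $H_i\to E_i\to H_{i+1}$. We call $Y$ \emph{split} if $u$ is onto. In that case $H_*(Y)\to E_*(Y)$ is injective and $\Delta=0$.

There is a natural map from $Y^{C_p}\wedge (BC_p)_+$ to the Borel construction of $Y$. Taking cross products with the generators of $H_{\mathrm{even}}(BC_p)$ gives maps
\[
\Phi_e:\bigoplus_{i\equiv e\ (2)}H_i(Y^{C_p})\to E_e(Y),\qquad u\Phi_{e+2}=\Phi_e,
\]
which are compatible with long exact sequences. By the localization theorem \cite{Bor60}, $\Phi_e$ is an isomorphism for $e\gg0$.

\begin{lem}\label{lem:smith}
\begin{enumerate}
\item $\dim H_*(Y^{C_p})\leq\dim H_*(Y)$, with equality if and only if $Y$ is split.
\item If $Y$ is split, then every $\Phi_e$ is onto.
\item If $H_{e+2j}(Y)=0$ for all $j\geq1$, then $\Phi_e$ is injective.
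\end{enumerate}
\end{lem}

\begin{proof}
We have $\dim H_*(Y)=\dim\ker u+\dim\operatorname{coker}u$. For $e\gg0$,
\[
\dim\ker u-\dim\operatorname{coker}u=\dim E_e+\dim E_{e+1}=\dim H_*(Y^{C_p}).
\]
This gives (1). Parts (2) and (3) follow from $\Phi_e=u^j\Phi_{e+2j}$ and the Gysin sequence.
\end{proof}

By the Thom isomorphism, we may formally desuspend $Y$ by a complex representation. Such a (de)suspension changes $\Phi_e$ only by a unit, namely the coefficient of an Euler class.

\subsection{The action filtration}
From now on $n=3$. Let $\varrho:\bbR^6\to\bbR$ be homogeneous of degree two with $\Sigma=\{\varrho=1\}$. Let $t>0$ not be the period of a closed orbit. Choose a convex function $h$ which is constant near $0$, has slope $t$ at infinity, and is strictly convex where $0<h'<t$. The action functional $\int\gamma^*\lambda-\int h(\varrho(\gamma))$ has an $S^1$-invariant reduction to finitely many Fourier modes \cite{AZ80,CZ84}; compare \cite{Vit89}. Let $\F(t)$ be the equivariant Conley index of the set of all bounded gradient trajectories of this reduction. It is well defined up to suspension by complex representations. We use the following standard properties.
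\begin{enumerate}
\item For small $t$, $\F(t)$ is a representation sphere. We normalize degrees so that its homology is in degree $3$.
\item Sublevel sets give maps $\F(s)\to\F(t)$ for $s<t$. The cofiber is the Conley index of the closed orbits with period in $(s,t)$ and the trajectories between them.
\item $\F(t)^{C_p}=\F(t/p)$, since the $C_p$-fixed loops are the $p$-fold iterates.
\item The direct limits of $H_*(\F(t))$ and $E_*(\F(t))$ vanish, as one sees by comparing $\Sigma$ with round spheres.
\item $\F(t)$ is unchanged under deformations of $\Sigma$ during which $t$ is never a period.
\end{enumerate}

\subsection{Isolated orbits}
We argue by contradiction, so the following is in force for the rest of the article.

\begin{assu}\label{assu}
$\Sigma\subset\bbR^6$ has exactly one simple closed orbit $x$, and its period is $1$.
\end{assu}

Let $P$ be the linearized return map of $x$, and let $2\tau$ be its mean index. We write $\mu_-$ and $\mu_+$ for the lower and upper Conley--Zehnder indices. Put
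\[
\F_k=\F(k+\tfrac12),\qquad \Lo_k=\F_k/\F_{k-1}.
\]
Thus $\F_k^{C_p}=\F_{\fl{k/p}}$ and $\Lo_{pk}^{C_p}=\Lo_k$, while $\Lo_k^{C_p}$ is trivial if $p\nmid k$. A class on $\Lo_k$ is \emph{closed} if it is killed by the connecting map $\partial$ to $\F_{k-1}$. We denote the spaces of closed classes by
\[
Z_{k,i}\subset H_i(\Lo_k),\qquad Z^E_{k,i}\subset E_i(\Lo_k).
\]

Gromoll--Meyer theory \cite{GM69,LLW14} gives
\begin{equation}\label{eq:gm}
\Lo_k\simeq S^1_+\wedge_{C_k}\big(S^{W_k}\wedge X_k\big).
\end{equation}
Here $W_k$ is the negative space of the Hessian, of normalized dimension $\mu_-(x^k)$. The space $X_k$ is the Conley index of an isolated critical point of a $C_k$-invariant function on $\ker(P^k-1)$, called the reduced function. If $j\mid k$, the data for $x^j$ are the $C_{k/j}$-fixed parts of the data for $x^k$. In particular, $X_k$ and the action of the generator on it depend only on $\ker(P^k-1)$. The generator of $C_k$ reverses the orientation of $W_k$ exactly when $k$ is even and $\mu_-(x^2)-\mu_-(x)$ is odd.

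Let $K_{k,*}=H_*(S^{W_k}\wedge X_k)$. It has bounded dimension and is supported in
\[
[\mu_-(x^k),\mu_+(x^k)]\subset[2k\tau-2,2k\tau+2].
\]
By the Wang sequence, $H_i(\Lo_k)=0$ unless $K_{k,i}$ or $K_{k,i-1}$ is non-zero, and $H_*(\Lo_k)$ has Euler characteristic zero. Also, $E_*(\Lo_k)$ vanishes below the lowest degree of $K_k$. If the characteristic does not divide $k$, then
\begin{equation}\label{eq:coprime}
E_i(\Lo_k)=K_{k,i}^{C_k},\qquad H_i(\Lo_k)\cong E_i(\Lo_k)\oplus\mathrm{tr}\,E_{i-1}(\Lo_k),
\end{equation}
and $\mathrm{tr}$ is injective.

Finally, the Conley index of an isolated critical point in $\bbR^\nu$ has the homology of $S^0$ at a minimum and of $S^\nu$ at a maximum. Otherwise its homology lies in degrees $1,\dots,\nu-1$; see, e.g., \cite[Section 3]{Bla24}. For $\nu\leq2$, it is therefore free and concentrated in one degree.

\subsection{First reductions}
The direct limit of $E_*(\F_k/\F_0;\bbQ)$ is $\bbQ$ in degrees $4,6,8,\dots$ and zero otherwise. Hence $\tau>0$, and the Morse inequalities give the resonance identity \cite{Vit89,LLW14}
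\begin{equation}\label{eq:resonance}
\tau=\lim_{k\to\infty}\frac1k\sum_{j\leq k}\chi\big(E_*(\Lo_j;\bbQ)\big).
\end{equation}

\begin{lem}
One of the following holds.
\begin{enumerate}
\item[(H)] $P$ is the sum of a planar map whose eigenvalues are roots of unity and a hyperbolic planar map.
\item[(E)] All eigenvalues of $P$ are roots of unity.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose no eigenvalue is a root of unity. Then $\tau\leq1$ by \eqref{eq:resonance}. All non-zero groups $E_*(\Lo_k;\bbQ)$ have the same parity, so nothing cancels and $\mu_-(x)\geq4$. This contradicts the strict inequality $\mu_-(x)<2\tau+2$ for a non-degenerate orbit.

The only other case to exclude is that one pair of eigenvalues consists of roots of unity and the other is an irrational rotation. Then $\tau$ is irrational. But the terms in \eqref{eq:resonance} are periodic in $j$, so $\tau$ is rational.
\end{proof}

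Write $\tau=\theta_1+\theta_2$, where $\theta_1,\theta_2\in\bbQ$ are the rotation numbers of the linearized flow, and let $d_i$ be the denominator of $\theta_i$. Fix an even $N>0$ with $N\theta_1,N\theta_2\in\bbZ$. The index iteration formulas \cite{Lon02} give $\mu_\pm(x^{k+N})=\mu_\pm(x^k)+2N\tau$, together with the following descriptions.

In case (H), let $\theta_2\in\frac12\bbZ$ belong to the hyperbolic plane. If $k\theta_1\notin\bbZ$, then $K_k$ is in degree $2\fl{k\theta_1}+1+2k\theta_2$. Otherwise it is in one of the degrees $2k\tau$, $2k\tau\pm1$.

In case (E), the semisimple part of $P$ is $\mathrm{diag}(e^{2\pi i\theta_1},e^{2\pi i\theta_2})$. Put
\[
\iota(k)=2\fl{k\theta_1}+2\fl{k\theta_2}+2.
\]
If exactly $j$ of the numbers $k\theta_1,k\theta_2$ are integers, then $K_k$ is supported in $[\iota(k)-2j,\iota(k)]$. We call $x^k$ a \emph{saddle} if $j=1$ and $K_{k,\iota(k)-1}\neq0$. We call it \emph{maximal} if $K_{k,\iota(k)}\neq0$; this includes all non-degenerate iterates. Maximality means that $\mu_+(x^k)=\iota(k)$ and the reduced function has a maximum, so $K_k$ is then one-dimensional. Both notions depend only on $\ker(P^k-1)$. By Bott's formula and restriction of the reduced function, if $x^k$ is maximal then so is $x^l$ for every $l\mid k$.

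In both cases we read off
\begin{equation}\label{eq:support}
K_{k,i}\neq0\ \Longrightarrow\ |i-2k\tau|\leq2,\ \text{ and }\ |i-2k\tau|\leq1\text{ if $i$ is odd}.
\end{equation}
In particular, all $K_k$ are supported in non-negative degrees.

\begin{lem}\label{lem:nosdm}
$K_k$ is supported in degrees strictly below $2k\tau+2$.
\end{lem}

\begin{proof}
Otherwise we are in case (E), and some $x^k$ with $k\theta_1,k\theta_2\in\bbZ$ is maximal. Then all iterates are maximal. The group $C_k$ acts trivially on $K_k$, because $\iota(2)-\iota(1)$ is even. So $E_*(\Lo_k;\bbQ)$ is $\bbQ$ in the even degree $\iota(k)$, and $\tau=1$ by \eqref{eq:resonance}. Nothing cancels, so $\iota(1)\geq4=2\tau+2$. Thus $x$ itself is a symplectically degenerate maximum, contrary to Theorem \ref{thm:sdm}.
\end{proof}

\subsection{Iteration}
\begin{lem}\label{lem:thom}
Suppose $\ker(P^{pk}-1)=\ker(P^k-1)$ and $s=\mu_-(x^{pk})-\mu_-(x^k)$ is even. Then $\Lo_{pk}$ is split and $H_{*+s}(\Lo_{pk})\cong H_*(\Lo_k)$. The map $\Phi_e$ for $\Lo_{pk}$ is injective on the sum of the $H_i(\Lo_k)$ with $i\leq e-s$, and it vanishes on the other summands.
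\end{lem}

\begin{proof}
By \eqref{eq:gm}, $\Lo_{pk}$ is a Thom space over its $C_p$-fixed set, and that fixed set is split. The bundle comes from an even-dimensional representation $V$ of $C_{pk}$ with $V^{C_p}=0$. The Euler class of $V$ lies in $H^{2j}(BC_{pk})=\bbF_p\cdot u^j$. It is non-zero, since its restriction to $C_p$ is non-zero. Under the Thom isomorphism, the inclusion of the fixed set is therefore a unit multiple of $u^j$. The claims follow.
\end{proof}

\begin{lem}\label{lem:periodic}
Let $1\leq k\leq R$, and let $A$ be a positive multiple of $Np^R$. Then $H_*(\Lo_{A+k})$ and $E_*(\Lo_{A+k})$ are the corresponding groups of $\Lo_k$, shifted up by $2A\tau$. Similarly, $\Phi_{e+2pA\tau}$ for $\Lo_{p(A+k)}$ is identified with $\Phi_e$ for $\Lo_{pk}$, up to a unit on each summand.
\end{lem}

\begin{proof}
Let $m=\gcd(k,Np^R)=\gcd(A+k,Np^R)$. Both spaces are Thom spaces over $S^1_+\wedge_{C_m}X_m$, with the same orientation character. The circle acts on this base through its $k/m$-th, respectively $(A+k)/m$-th, power. These exponents are prime to $p$, so they only rescale $u$ by a unit. The same applies to $pk$ and $p(A+k)$. The inclusions of the fixed sets differ only in the Euler classes of $W/W^{C_p}$. As in the previous proof, these are non-zero elements of one-dimensional groups. Their degrees have the same parity, so they agree up to a unit and a power of $u$.
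\end{proof}

\section{Smith theory}
\subsection{Saturated levels}
Every class in $H_*(\F_k)$ is eventually killed. By \eqref{eq:support}, $H_*(\F_k)$ is thus supported within a bounded distance of $2k\tau$, and only boundedly many $\Lo_j$ contribute to these degrees. Hence
\[
B=\max_k\dim H_*(\F_k)
\]
is finite. Call $k$ \emph{saturated} if $\dim H_*(\F_{\fl{k/p}})=B$. By Lemma \ref{lem:smith}, $\F_k$ is then split with homology of dimension $B$, and $pk,\dots,pk+p-1$ are saturated too. So there are arbitrarily long intervals of saturated integers.

Call a positive multiple $A$ of $Np^R$ \emph{$R$-deep} if, for every $i\geq-R$, all integers within distance $R$ of $p^iA$ are saturated. Such $A$ exist: take a multiple of $N$ in the middle of a long saturated interval, and multiply it by $p^R$. If $A$ is $R$-deep, so is $pA$.

\begin{lem}\label{lem:deep}
Assume case (E). Let $A$ be $R$-deep and $0<|k-A|<R$. Suppose that $x^k$ is non-degenerate, or that $p\nmid N$ and exactly one of $k\theta_1,k\theta_2$ is an integer. Let $K_k$ be concentrated in degree $\mu$. Then the closed classes in $H_*(\Lo_k)$ are exactly those of degree $\mu+1$.
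\end{lem}

\begin{proof}
We prove this for the integers $k/p^i$ in turn, starting with the one prime to $p$. Each of them is saturated, as is its predecessor, and each satisfies the same hypothesis on $x^k$. Denote the current one again by $k$. Since $H_*(\F_{k-1})$ and $H_*(\F_k)$ have equal dimension, the closed classes make up half of $H_*(\Lo_k)$. By \eqref{eq:coprime} and Lemma \ref{lem:thom}, $H_\mu(\Lo_k)$ and $H_{\mu+1}(\Lo_k)$ have equal dimension. So it suffices to show that $H_{\mu+1}(\Lo_k)$ consists of closed classes.

If $p\nmid k$, then $H_{\mu+1}(\Lo_k)=\Delta H_\mu(\Lo_k)$, and $\partial\Delta=\pm\Delta\partial=0$ because $\F_{k-1}$ is split. If $p\mid k$, then by Lemma \ref{lem:thom} the image of $\beta\in H_{\mu+1}(\Lo_k)$ in Borel homology is $\Phi_{\mu+1}$ of a top-degree class on $\Lo_{k/p}$. That class is closed by induction. Hence $\partial\beta$ vanishes in $E_*(\F_{k-1})$, into which $H_*(\F_{k-1})$ injects.
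\end{proof}

\subsection{A Morse inequality}
Fix an odd integer $e\geq3$, and put
\[
r_k=\dim\Phi_e\big(H_3(\Lo_k)\oplus H_5(\Lo_k)\oplus\cdots\big),
\]
where $\Phi_e$ takes values in $E_e(\Lo_{pk})$.

\begin{prop}\label{prop:morse}
For every prime $p$ and every odd $e\geq3$,
\[
\sum_{k\geq1}\dim Z^E_{k,e}<\sum_{k\geq1}\big(\dim Z_{k,1}+r_k\big).
\]
In particular, the inequality
\begin{equation}\label{eq:star}
\dim Z^E_{pk,e}\geq\dim Z_{k,1}+r_k
\end{equation}
fails for some $k$.
\end{prop}

\begin{proof}
Consider any filtration with acyclic direct limit. Let $h_i$ be the Betti numbers of its initial term. Let $c_i$ and $z_i$ be the total dimensions, over all graded pieces, of the homology and of the closed classes in degree $i$. Every class is eventually killed, so $c_{i+1}=z_{i+1}+z_i+h_i$. Therefore
\begin{equation}\label{eq:count}
z_j=\sum_{i\leq j}(-1)^{j-i}c_i+\sum_{i<j}(-1)^{j-i}h_i.
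\end{equation}

Choose $R$ with $2R\tau>e+2$. For $A=0$, or for $A$ which is $R$-deep, put
\[
z(A)=\sum_{k\geq1}\dim Z_{A+k,\,1+2A\tau},\qquad z^E(A)=\sum_{k\geq1}\dim Z^E_{A+k,\,e+2A\tau}.
\]
We apply \eqref{eq:count} to the filtration which starts at $\F_A$, with degrees shifted down by $2A\tau$. Only $k\leq R$ matter. By Lemma \ref{lem:periodic}, the first sum in \eqref{eq:count} is independent of $A$, both for $H_*$ and for $E_*$.

For $A=0$, the second sum is $0$ for $z(0)$ and $(e-3)/2$ for $z^E(0)$, because $E_*(\F_0)$ is one-dimensional in degrees $3,5,\dots$. Now let $A$ be $R$-deep. By \eqref{eq:support} and Lemma \ref{lem:nosdm}, the shifted homology of $\F_A$ lies in degrees $-1,0,1,2$. Its Betti numbers satisfy $h_{-1}-h_0+h_1-h_2=1$, since the Euler characteristic is that of $\F_0$. As $\F_A$ is split, its Borel homology in shifted degree $i$ has dimension $h_i+h_{i-2}+\cdots$. Writing $y(A)=h_{-1}-h_0$, the second sum is $y(A)$ for $z(A)$, and $y(A)+(e-1)/2$ for $z^E(A)$. Thus
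\[
z(A)=z(0)+y(A),\qquad z^E(A)=z^E(0)+y(A)+1.
\]
The integers $y(p^jA)$ are bounded, so after replacing $A$ by some $p^jA$ we have $y(pA)\geq y(A)$. Then
\begin{equation}\label{eq:lower}
z^E(pA)-z(A)\geq z^E(0)-z(0)+1.
\end{equation}

On the other hand, $\F_{pA+m}$ is split for $m\leq R$, so $\Phi$ is onto its Borel homology. The closed Borel classes on $\Lo_{pA+m}$ are therefore the images under $\Phi$ of the closed classes on its $C_p$-fixed set. There are none unless $m=pk$. In that case, by Lemma \ref{lem:periodic}, those of degree $e+2pA\tau$ span a space of dimension at most $\dim Z_{A+k,1+2A\tau}+r_k$. Hence $z^E(pA)-z(A)\leq\sum r_k$. Together with \eqref{eq:lower}, this proves the proposition.
\end{proof}

Note that $\Phi_e$ sends closed classes to closed classes. So \eqref{eq:star} holds whenever $r_k=0$ and $\Phi_e$ is injective on $H_1(\Lo_k)$.

\subsection{Large primes}
\begin{cor}\label{cor:saddle}
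Case (E) holds. After renumbering $\theta_1,\theta_2$, we have $d_1\tau<1$, and $x^{d_1}$ is a saddle.
\end{cor}

\begin{proof}
Choose a prime $p\equiv1\pmod N$ with $p\tau>1$. Lemma \ref{lem:thom} applies to every $k$, with $s=2(p-1)k\tau$.

Take $e=2p-1$. By \eqref{eq:support}, $H_1(\Lo_k)\neq0$ implies $k\tau\leq1$, so $\Phi_e$ is injective on $H_1(\Lo_k)$. If $r_k\neq0$, then $k\tau<1$, there is no homology above degree $3$, and $\Phi_e$ is injective on $H_1\oplus H_3$. By Proposition \ref{prop:morse}, some $k$ with $k\tau<1$ thus has a non-closed class in $H_3(\Lo_k)=\mathrm{tr}\,E_2(\Lo_k)$. The boundary of this class lies in $\mathrm{tr}\,E_1(\F_{k-1})$. We conclude that
\begin{equation}\label{eq:pair}
E_1(\Lo_j)\neq0\ \text{ and }\ E_2(\Lo_k)\neq0\ \text{ for some }j<k<1/\tau.
\end{equation}

Suppose case (H) holds. If $\theta_2\in\bbZ$, then all iterates with $k\tau<1$ are non-degenerate of odd index, which contradicts \eqref{eq:pair}. If $\theta_2\notin\bbZ$ and $d_1$ is even, these iterates are again non-degenerate. The odd iterates have even index, and the even ones have $E_*=0$ because $C_k$ reverses the orientation of $W_k$. This also contradicts \eqref{eq:pair}.

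Finally, let $\theta_2\notin\bbZ$ with $d_1$ odd. For even $k$, the $d_1$-th power of the generator of $C_k$ acts trivially on $X_k$ and reverses the orientation of $W_k$, so $\Lo_k$ is acyclic. For odd $k$, the degree of $K_k$ is within $1$ of $2k\tau$, and it is odd only if it equals $2k\tau$. So $H_1(\Lo_k)\neq0$ implies $k\tau\leq\frac12$, while $H_{\geq3}(\Lo_k)\neq0$ implies $k\tau\geq\frac12$. Now take $e=p$. By Lemma \ref{lem:thom}, $\Phi_e$ is injective on every $H_1(\Lo_k)$ and every $r_k$ vanishes. This contradicts Proposition \ref{prop:morse}.

So case (E) holds. In \eqref{eq:pair}, $K_j$ has odd degree and $j\tau\notin\bbZ$. Hence $x^j$ is a saddle, say with $j\theta_1\in\bbZ$. Then $d_1\mid j$, and $x^{d_1}$ is a saddle too.
\end{proof}

\section{Floer theory}
\subsection{Local perturbations}
We will compute products on a nearby hypersurface $\Sigma'$, on which $x$ still has period $1$ and is \emph{linear}. This means that there are coordinates $(r,t,z)\in\bbR\times S^1\times\bbC^2$ near $x$ in which
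\[
\omega=dr\wedge dt+\omega_{\mathrm{std}},\qquad \varrho=r+\pi\theta_1'|z_1|^2+\pi\theta_2'|z_2|^2,
\]
where $\varrho$ is now the homogeneous function of $\Sigma'$.

\begin{lem}\label{lem:perturb}
Fix $T$. For small $\epsilon>0$ there are such perturbations of three kinds. In each, every closed orbit of period at most $T$ has period close to an integer $k$. Apart from $x^k$, the orbits with period close to $k$ have periods bounded away from $k$, and there are none if $x^k$ is non-degenerate on $\Sigma$. Up to errors $o(\epsilon)$ in $\theta'$, the three kinds are as follows.
\begin{enumerate}
\item[$(-)$] $\theta'=(\theta_1-\epsilon,\theta_2-\epsilon)$, and the other periods near $k$ are larger than $k$.
\item[$(+)$] $\theta'=(\theta_1+\epsilon,\theta_2+\epsilon)$, and the other periods near $k$ are smaller than $k$.
\item[$(\mp)$] If $d_1=2$: $\theta'=(\theta_1-\epsilon,\theta_2+\epsilon/2)$, and for odd $k$ the other periods near $k$ are smaller than $k$.
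\end{enumerate}
\end{lem}

\begin{proof}
Near $x$, write $\lambda=(1-Q_t(z)+O(|z|^3))\,dt+\lambda_{\mathrm{std}}$ with $Q_t$ quadratic. By Corollary \ref{cor:saddle} we have $d_1\neq d_2$, so $P$ splits into two planes. After conjugating any Jordan block to be small, we may assume that $Q_t$ splits and is within $o(\epsilon)$ of $\pi\sum\theta_i|z_i|^2$.

Let $\chi$ be a concave function with $\chi(s)=s$ near $0$ and $\chi$ constant for large $s$. Let $q=\pi|z|^2$. Multiply $\lambda$ by $1+\epsilon\delta^2\chi(q(z)/\delta^2)$, with $\delta$ small. An orbit which misses the tube where this factor varies is an old orbit, so it is an iterate of $x$, which is absurd. Hence all closed orbits of period at most $T$ stay within $O(\delta)$ of $x$. After rescaling $z$ by $1/\delta$, they subconverge as $\delta\to0$ to $k$-periodic orbits of the Hamiltonian $Q_t-\epsilon\chi(q)$. Their periods are
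\[
k+\epsilon\delta^2\int\big(\chi(q)-q\chi'(q)\big)\,dt+o(\delta^2).
\]
By concavity, the integral is positive unless the limit orbit stays where $\chi(q)=q$. There the system is linear and non-degenerate, so the orbit is $x^k$. If $x^k$ was non-degenerate to begin with, then for small $\epsilon$ the limit system has no non-zero $k$-periodic orbit. Finally, cut off the cubic terms in a much smaller tube. This is a $C^2$-small change near a non-degenerate orbit, so it creates no new orbits of period at most $T$. This gives $(-)$, and replacing $\epsilon$ by $-\epsilon$ gives $(+)$.

For $(\mp)$, start from $(+)$ and repeat the construction at a smaller scale, with $2\epsilon$ in place of $\epsilon$ and $q=\pi(|z_1|^2+|z_2|^2/4)$. The limit system rotates the two planes with frequencies $\theta_1+\epsilon-2\epsilon\chi'$ and $\theta_2+\epsilon-\epsilon\chi'/2$. So it has no non-zero orbit of odd period $k\leq T$.
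\end{proof}

We always take $T$ larger than all the levels under discussion. The spaces $\F_k$ are unchanged by these perturbations. Let $\F_k^-$ and $\F_k^+$ be the levels of $\Sigma'$ just below and just above $k$, so that we have maps
\[
\F_{k-1}\to\F_k^-\to\F_k^+\to\F_k.
\]
The homology of $\F_k^+/\F_k^-$ has two generators $\xi_k$ and $\beta_k$, of degrees
\begin{equation}\label{eq:degrees}
|\xi_k|=2\fl{k\theta_1'}+2\fl{k\theta_2'}+2,\qquad|\beta_k|=|\xi_k|+1.
\end{equation}
The image in this group of a class on $\F_k^+$ is its \emph{leading term}. We say that $\xi_k$ or $\beta_k$ is closed if it is a leading term. When $x^k$ is non-degenerate on $\Sigma$, this agrees with our earlier usage.

\begin{lem}\label{lem:cluster}
\begin{enumerate}
\item Let $x^k$ be maximal, and use $(+)$, or $(\mp)$ with $k$ odd. Then $\F_k^+=\F_k$, and $\Lo_k\to\F_k^+/\F_k^-$ is an isomorphism on homology.
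\item If $p\nmid N$ and $p\mid k$, then $\F_k^+/\F_{k-1}$ is split.
\end{enumerate}
\end{lem}

\begin{proof}
As $\delta\to0$, the orbits with period near $k$, and the trajectories between them, converge to the critical circle of $x^k$. Near this circle the Hessian changes by $O(\epsilon)$ in the coordinates above.

For (1), reduce the functional on a slice to a disc $D$ in the generalized $1$-eigenspace of $P^k$. Before the perturbation, it has a strict maximum at $0$. Afterwards, $0$ is a non-degenerate maximum and is the highest critical point. On the slice, the map in question is thus $H_*(D,\partial D)\to H_*(D,D\setminus0)$.

For (2), every eigenvalue of $P$ which is a $k$-th root of unity is a $(k/p)$-th root of unity. So the Hessian is non-degenerate in the directions normal to the $C_p$-fixed subspace, and it stays so after the perturbation. By the parametrized Morse lemma, $\F_k^+/\F_{k-1}$ is the Thom space of a complex bundle over its $C_p$-fixed set. It is therefore split.
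\end{proof}

\subsection{Filtered complexes}
We need negative iterates as well, so we use V-shaped Hamiltonians. Choose functions $f,g$ on $[0,\infty)$ which are constant near $0$, with $f(\varrho)=\varrho$ for $\varrho\geq\frac12$. Let $g$ be non-increasing on $[0,1]$, convex on $[\frac34,\infty)$, and equal to $(\varrho-1)^2$ near $1$. We require $g(\frac34)$ and $-g'(\frac34)$ to be very large, and $g$ to be linear of very large generic slope at infinity. For an integer $m$ with $0<|m|<T$ and a weight $w\in\{1,2,3\}$, consider
\[
H_{m,w}=mf(\varrho)+wg(\varrho).
\]
Its orbits in $\{\varrho\geq\frac34\}$ are Reeb orbits of signed period $m+wg'(\varrho)$. Their action $w(\varrho g'-g)$ has the same sign as $g'$. The other orbits have negative action, and they affect the homology only in degrees which tend to $-\infty$ as $g$ becomes steeper. We ignore those degrees.

Perturb $H_{m,w}$ slightly to make it non-degenerate. Let $C_m^-$ be the Floer subcomplex of action below the circle of $x^m$. Let $C_m^+$ be obtained from it by adding the two generators $\xi_m,\beta_m$ of that circle, whose degrees are given by \eqref{eq:degrees}. We suppress $w$ from the notation. These complexes compute Rabinowitz Floer homology truncated just below and just above $m$ \cite{CFO10,CO18}. We use two known facts about them.

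\begin{prop}\label{prop:floer}
Let $m>0$.
\begin{enumerate}
\item $H_*(C_m^-)\to H_*(C_m^+)$ is identified with $H_*(\F_m^-)\to H_*(\F_m^+)$, and the Batalin--Vilkovisky operator corresponds to $\Delta$.
\item If $\xi_m$ is not closed, then $\beta_{-m}$ is the leading term of a cycle in $C^+_{-m}$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) In the degrees we consider, the continuation map from filtered symplectic homology is an isomorphism, by the exact sequence of \cite[Proposition 2.9]{CFO10}. Filtered Floer homology on $\bbR^{2n}$ is the filtered Morse homology of the action functional, and hence of its finite-dimensional reduction; see \cite{Vit96,Hec13}, and \cite{GR24} for the compatibility with loop rotation. The comparison map and the homotopy relating the two operators $\Delta$ are integer counts of trajectories, so they may be taken with any coefficients.

(2) Rabinowitz Floer homology in a window of negative actions is dual to symplectic homology in the opposite window, with degree $i$ corresponding to $1-i$ \cite{CFO10,CO18}. Under this duality, $\beta_{-m}$ is dual to $\xi_m$. So $\partial\beta_{-m}\neq0$ would mean that $\xi_m$ is hit by the connecting map from higher action. But then $\xi_m$ would be closed.
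\end{proof}

\subsection{Products}\label{subsec:products}
Let $S=\bbC\setminus\{\zeta_1,\dots,\zeta_\ell\}$, with inputs $(m_i,w_i)$ at the points $\zeta_i$ and output $(m,w)=(\sum m_i,\sum w_i)$ at $\infty$. We assume $m\neq0$. Choose closed one-forms $\alpha$ and $\alpha'$ on $S$ which equal $m_i\,dt$ and $w_i\,dt$ on the input ends, and $m\,dt$ and $w\,dt$ on the output end. We use Floer's equation for the Hamiltonian one-form $f(\varrho)\alpha+g(\varrho)\alpha'$.

Very near $x$, we replace $g(\varrho)$ by $(r-1)^2$, using a cut-off which depends only on $r,|z_1|,|z_2|$. This is a $C^2$-small change which creates no orbits, and the two Hamiltonians still Poisson commute. So the curvature vanishes, and the energy of a solution is its loss of action. After a small perturbation, the resulting operations send inputs in the $C^+_{m_i}$ to $C^+_m$. They take values in $C_m^-$ as soon as one input lies in $C^-_{m_i}$. The same holds for compact families of surfaces.

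Leading terms count solutions of very small energy. By compactness, these lie near the solutions of zero energy, which are contained in $x$. Near $x$ we choose the almost complex structure and the perturbations to be split. The equation then decouples into three parts.

The first part is for $(r,t)$. Subtracting from $t$ a circle-valued primitive of $\alpha$ turns it into Floer's equation on an annulus for $(r-1)^2\alpha'$, near the circle of constant orbits. For a fixed generic $S$, it computes the cup product on $H^*(S^1)$, with $\beta$ the unit and $\xi$ the generator of $H^1$.

The other two parts are the linear equations
\begin{equation}\label{eq:normal}
(dz_j-2\pi i\theta_j'z_j\alpha)^{0,1}=\nu_j,\qquad j=1,2,
\end{equation}
where $\nu_j$ is a small compactly supported perturbation. Write
\[
\alpha=-\frac1{2\pi}\sum_i m_i\,d\arg(\zeta-\zeta_i)+d\gamma
\]
with $\gamma$ real. Dividing $z_j$ by
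\[
\sigma_j=e^{2\pi i\theta_j'\gamma}\prod_i|\zeta-\zeta_i|^{m_i\theta_j'}
\]
turns the operator in \eqref{eq:normal} into $\overline\partial$. The decay conditions allow a pole of order $\fl{m_i\theta_j'}$ at $\zeta_i$, and they require a zero of order $\fl{m\theta_j'}+1$ at $\infty$. So this is the $\overline\partial$-operator of $\mathcal O(-1-\kappa_j)$, where
\[
\kappa_j=\fl{m\theta_j'}-\sum_i\fl{m_i\theta_j'}\geq0.
\]
It is injective, and its cokernel has complex dimension $\kappa_j$. We call $(\kappa_1,\kappa_2)$ the \emph{carry} of $(m_1,\dots,m_\ell)$. If the carry is zero, then \eqref{eq:normal} has a unique, regular solution. This proves the following.

\begin{prop}\label{prop:product}
If $(m_1,m_2)$ has zero carry, then on leading terms
\[
\beta_{m_1}\beta_{m_2}=\pm\beta_{m_1+m_2},\qquad\xi_{m_1}\beta_{m_2}=\pm\xi_{m_1+m_2}.
\]
In either formula, if both factors are closed then so is the product.
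\end{prop}

\subsection{A secondary operation}
\begin{prop}\label{prop:secondary}
Let $m_1,m_2,m_3>0$ have sum $m$. Suppose that each pair has zero carry, that the triple has carry $(1,0)$, and that $p\nmid\fl{m\theta_1'}$. Let $a,b,c$ be classes on $\F^+_{m_1},\F^+_{m_2},\F^+_{m_3}$ with leading terms $\xi_{m_1},\beta_{m_2},\beta_{m_3}$. Suppose $\Delta$ kills $a,b,c,ab,ac,bc$ and all of $H_*(\F_m^-)$. Then $\xi_m$ is closed.
\end{prop}

\begin{proof}
Consider the space of surfaces $S$ with three inputs and with markers at all ends. The seven-term relation \cite{Get94} says that seven loops of broken surfaces together bound a family of such surfaces, parametrized by a compact oriented surface $\Lambda$. Represent $a,b,c$ by cycles. Counting solutions over $\Lambda$ gives a chain $\Psi\in C_m^+$ of degree $|\xi_m|$ with
\begin{equation}\label{eq:seven}
\begin{split}
\partial\Psi={}&\pm\Delta\big((ab)c\big)\pm\Delta(ab)\,c\pm\Delta(ac)\,b\pm\Delta(bc)\,a\\
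&\pm\big((\Delta a)b\big)c\pm\big(a(\Delta b)\big)c\pm(ab)(\Delta c).
\end{split}
\end{equation}

Each term on the right is the boundary of a chain in $C_m^-$. Indeed, the cycle $(ab)c$ has degree $|\xi_m|-2$, so it lies in $C_m^-$, and $\Delta$ vanishes on the homology of that complex. For $y\in\{a,b,c,ab,ac,bc\}$, we have $\Delta y=\partial y'$ in the relevant complex $C^+$. The degree of $y'$ exceeds the degrees of both leading generators. So $y'$ lies in $C^-$, and its product with the remaining factors lies in $C_m^-$. It follows that the leading term of $\Psi$ is closed. We claim that this term is $\pm\fl{m\theta_1'}\,\xi_m$.

The equation for $z_2$ is uniquely solvable. By Serre duality, the equation for $z_1$ is solvable exactly when
\[
o=\int_S\sigma_1^{-1}\nu_1\wedge\prod_i(\zeta-\zeta_i)^{\fl{m_i\theta_1'}}d\zeta
\]
vanishes. Here we align the positive real axis with the output marker, and we choose the real function $\gamma$ continuously over $\Lambda$. Over each zero of $o$, the equation for $(r,t)$ contributes the cup product $\xi\cdot1\cdot1=\xi$. So the coefficient of $\xi_m$ in $\Psi$ is, up to sign, the winding number of $o$ along $\partial\Lambda$.

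In every term of \eqref{eq:seven}, the carry occurs in the last pair of pants. On that component we use a fixed $\nu_1$ with non-zero obstruction, and on the other components we take $\nu_1=0$. Glue with long necks. Along each of the last six loops, the last pair of pants stays fixed in $\bbC$, while the moving part shrinks to one of its punctures. So $o$ is close to a non-zero constant, and its winding number is zero. Along the first loop, the whole configuration, including $\nu_1$, rotates once about the origin. Rotation by an angle $\phi$ multiplies $o$ by $e^{ij\phi}$, where
\[
j=1+\sum_i\fl{m_i\theta_1'}=\fl{m\theta_1'}.
\]
This proves the claim, and hence the proposition.
\end{proof}

\section{A second closed orbit}
In this section $r_k$ refers to $p=2$ and $e=3$. We will verify \eqref{eq:star} for these values and for all $k$. Braces denote fractional parts.

\subsection{Reduction to maximal iterates}
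\begin{lem}\label{lem:reduce}
Inequality \eqref{eq:star} holds for $k$, unless $x^k$ is maximal, $\iota(k)=2$, and $r_k=1$. In this remaining case, if $x^k$ is degenerate then $d_2\mid k$ and $k\tau\leq\frac12$.
\end{lem}

\begin{proof}
If $k\tau>1$, then $H_1(\Lo_k)=0$ and $E_3(\Lo_{2k})=0$ by \eqref{eq:support}. If $k\tau=1$ and $x^k$ is non-degenerate, then $x^k$ is maximal with $\iota(k)=2$. If $k\tau=1$ and $x^k$ is degenerate, then both $k\theta_i$ are integers. In that case Lemma \ref{lem:thom}, with $s=2$, shows that $\Phi_3$ is injective on $H_1(\Lo_k)$ and that $r_k=0$.

Now let $k\tau<1$, so that $\iota(k)\leq2$ and $\iota(2k)\leq4$. Suppose $x^k$ is not maximal with $\iota(k)=2$. Then $K_k$ is supported in degrees at most $1$, so $r_k=0$. Moreover $K_{2k,4}=0$. Otherwise $x^{2k}$, and hence $x^k$, would be maximal, and $4=\iota(2k)\leq2\iota(k)+2$ would force $\iota(k)=2$. So $H_{\geq5}(\Lo_{2k})=0$, and $\Phi_3$ is injective by Lemma \ref{lem:smith}.

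If $x^k$ is maximal with $\iota(k)=2$, then $H_*(\Lo_k)$ is $\bbF_2$ in degrees $2$ and $3$. So $Z_{k,1}=0$ and $r_k\leq1$, and only $r_k=1$ needs attention. Suppose in addition that $x^k$ is degenerate. Then $k\tau<1$. Since $x^{d_1}$ is a saddle, we have $k\theta_2\in\bbZ$ and $\{k\theta_1\}=k\tau$. If $k\tau>\frac12$, then $x^{2k}$ is maximal with $\iota(2k)=4$, and $r_k=0$.
\end{proof}

\subsection{Non-degenerate iterates}
\begin{lem}\label{lem:nondeg}
If $x^k$ is non-degenerate, $\iota(k)=2$, and $r_k=1$, then $Z^E_{2k,3}\neq0$.
\end{lem}

\begin{proof}
Let $R>k$, let $A$ be $R$-deep for $p=2$, and use the perturbation $(-)$. Then $\F_{2k}^-=\F_{2k-1}$. The map from $\Lo'=\F_{2k}^+/\F_{2k-1}$ to $\Lo_{2k}$ is an equivalence on $C_2$-fixed sets, because $x^k$ is non-degenerate. So $\Phi_3$ factors through $E_3(\Lo')$. Since $r_k=1$, the map $E_3(\Lo')\to E_3(\Lo_{2k})$ is non-zero. By \eqref{eq:degrees}, this forces $(k,k)$ to have zero carry, and then $E_3(\Lo')$ is spanned by the image of $\beta_{2k}$. It remains to show that $\beta_{2k}$ is closed.

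By Lemma \ref{lem:deep}, $\beta_{A+k}$ is closed and $\xi_{A-k}$ is not. By Proposition \ref{prop:floer}, $\beta_{k-A}$ is closed. Since $A\theta_i\in\bbZ$ and $k\theta_i\notin\bbZ$, the pair $(k+A,k-A)$ has the same carry as $(k,k)$. By Proposition \ref{prop:product}, $\beta_{2k}=\beta_{k+A}\beta_{k-A}$ is closed.
\end{proof}

\subsection{Degenerate iterates}
\begin{lem}\label{lem:deg}
If $x^{d_2}$ is maximal and $d_2\tau\leq\frac12$, then $(d_1,d_2,\tau)=(3,2,\frac16)$ and $\iota(1)=0$.
\end{lem}

\begin{proof}
Let $v$ and $v'$ be the denominators of $d_2\theta_1$ and $d_1\theta_2$. They are coprime, and $vd_2=v'd_1$. Both are at least $2$, because $d_1\tau$ and $d_2\tau$ lie in $(0,1)$. In particular $x$ is non-degenerate. Since $\{\theta_1\}\geq1/d_1>\tau$, we have $\{\theta_1\}+\{\theta_2\}=1+\tau$, so $\iota(1)=0$. Write
\[
\{\theta_1\}=1-\eta,\qquad\{\theta_2\}=\eta'=\eta+\tau,\qquad\text{where }\eta\geq1/d_1>\tau.
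\]
Let $j\geq1$ be the largest integer with $j\eta'<1$. Then $j\eta'\geq j/(j+1)$. The iterate $x^j$ is non-degenerate with $\iota(j)=0$, so $\xi_j$ is closed for degree reasons.

\emph{Step 1: $j\eta\leq1/v$.} Suppose not. Choose a positive multiple $l$ of $d_2$ with $\{l\theta_1\}=1/v$. Take a prime $p\nmid N$ and an $R$-deep $A$ with $R>j+l$, and use the perturbation $(+)$. The iterate $x^{A+l}$ is maximal, so $\beta_{A+l}$ is closed by Lemmas \ref{lem:deep} and \ref{lem:cluster}. Since $(1-j\eta)+1/v<1$, the pair $(j,A+l)$ has zero carry and $x^{A+l+j}$ is non-degenerate. By Proposition \ref{prop:product}, $\xi_{A+l+j}$ is closed. This contradicts Lemma \ref{lem:deep}.

\emph{Step 2: arithmetic.} We have $j\eta>j\eta'/2\geq\frac14$, so $v\leq3$. Hence $d_2\tau=1/v$ and $\tau=1/(v'd_1)\leq\eta/v'$. This gives
\[
\frac1v\geq j\eta\geq\frac{v'}{v'+1}\cdot\frac j{j+1}.
\]
If $v=3$, then equality holds throughout, with $v'=2$ and $j=1$. So $\eta=\frac13$ and $\eta'=\frac12$, which is the conclusion of the lemma.

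Let $v=2$. Then $v'\geq3$ is odd and $d_1$ is even. If $j\geq2$, equality holds again and gives $\eta=\frac14$ and $\eta'=\frac13$. Then $v=4$, which is absurd. So $j=1$, and $\frac12\geq\eta\geq\frac12-\tau>\frac12-\frac1{d_1}$. Hence $\eta=\frac12$.

\emph{Step 3: the multiplier $-1$.} It remains to exclude the case where $d_1=2$, $d_2\geq3$ is odd, and $\tau=1/(2d_2)$. Choose a prime $p\equiv1\pmod N$. Let $A$ be $R$-deep with $R>p(d_2+1)$, and let $A'$ be $R'$-deep with $R'>A+p(2d_2+1)$. Put
\[
m_1=p,\qquad m_2=A+pd_2,\qquad m_3=A'+pd_2,\qquad m=m_1+m_2+m_3,
\]
and use the perturbation $(\mp)$. The $m_i$ are odd multiples of $p$. Each $\{m_i\theta_1'\}$ is slightly below $\frac12$, while $\{m_2\theta_2'\}$ and $\{m_3\theta_2'\}$ are slightly above $0$. So the carries are as in Proposition \ref{prop:secondary}. Moreover,
\[
2\fl{m\theta_1'}=2\theta_1m-1\equiv-1\pmod p.
\]

We first construct $a$. Let $s=\iota(p)=2(p-1)\tau$. The class $\xi_1$ is closed, so it lifts to $H_0(\F_1)$. Apply $\Phi_s$ to a lift, and call the result $\bar a\in E_s(\F_p)$. The class $\bar a$ is divisible by $u$, and by Lemma \ref{lem:thom} it is non-zero in $E_s(\Lo_p)$. For $k>p$, the homology of $\Lo_k$ lies in degrees at least $s$, by \eqref{eq:support}. So $H_*(\F_p)$, and hence $E_*(\F_p)$, vanishes in degrees at most $s-2$. Thus $u\bar a=0$, and $\bar a$ comes from a class $a\in H_s(\F_p)$. After scaling, its leading term is $\xi_p$. We have $\Delta a=\mathrm{tr}\,\bar a=0$, because $\bar a$ is divisible by $u$.

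Next, $x^{m_2}$ and $x^{m_3}$ are maximal. By Lemmas \ref{lem:deep} and \ref{lem:cluster}, there are classes $b$ and $c$ with leading terms $\beta_{m_2}$ and $\beta_{m_3}$.

Let $y\in H_*(\F_k^+)$ be one of $b,c,ab,ac,bc$. Its level $k$ is saturated and divisible by $p$. By Lemma \ref{lem:cluster}(2), $\Delta y$ is the image of a class $y_1$ on $\F_{k-1}$. Since $\F_k$ is split, $y_1$ vanishes on $\F_k$. So $y_1=\partial y_2$ with $y_2\in H_{|y|+2}(\Lo_k)$. There are three cases.
\begin{itemize}
\item For $y=b$ or $c$, we have $|y|+2=\iota(k)+3$, so $y_2=0$.
\item For $y=bc$, we have $|y|+2=\iota(k)+1=2k\tau+3$, so $y_2=0$ by Lemma \ref{lem:nosdm}.
\item For $y=ab$ or $ac$, the iterate $x^k$ is a saddle and $|y|+2=\iota(k)$. So $y_2$ is closed by Lemma \ref{lem:deep}.
\end{itemize}
In each case $\Delta y=0$. Finally, $x^m$ is non-degenerate, so $\F_m^-=\F_{m-1}$, which is split. By Proposition \ref{prop:secondary}, $\xi_m$ is closed. This contradicts Lemma \ref{lem:deep}.
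\end{proof}

\subsection{Proof of the main result}
\begin{thm}[Theorem \ref{thm:main}]
Every smooth compact star-shaped hypersurface $\Sigma\subset\bbR^6$ carries at least two simple closed Reeb orbits.
\end{thm}

\begin{proof}
There is at least one orbit by \cite{Rab78}. If there is only one, then Assumption \ref{assu} holds after rescaling. Take $p=2$ and $e=3$. By Proposition \ref{prop:morse}, inequality \eqref{eq:star} fails for some $k$. By Lemmas \ref{lem:reduce} and \ref{lem:nondeg}, the iterate $x^k$ is degenerate and maximal, with $r_k=1$, $d_2\mid k$ and $k\tau\leq\frac12$. Lemma \ref{lem:deg} then gives $k=2$ and $\iota(1)=0$.

The homology of $\F_1$ therefore lies in degrees $0$, $1$ and $3$. So the generator of $H_3(\Lo_2)$ is closed. Since $r_2=1$, its image under $\Phi_3$ is a non-zero element of $Z^E_{4,3}$. As $Z_{2,1}=0$, inequality \eqref{eq:star} holds for $k=2$ after all. This contradiction proves the theorem.
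\end{proof}

\end{document}
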